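# The generalized Ogg conjecture for Drinfeld modular Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every level $N\in\mathbb F_q[T]$, the rational torsion subgroup of the Drinfeld modular Jacobian $J_0(N)$ is the group of classes of rational cuspidal divisors. The result includes the primes dividing $q-1$ and the characteristic. We also prove an analogue of Vatsal's theorem on $\mu$-type subgroups.

## 1. Introduction

Let $q$ be a power of a prime $p$. Put $A=\mathbb F_q[T]$ and $F=\mathbb F_q(T)$. For monic $N\in A$, let $J_0(N)$ be the Jacobian of the Drinfeld modular curve $X_0(N)$ over $F$. Let $\mathcal T(N)=J_0(N)(F)_{\rm tors}$, and let $\mathcal C(N)$ be the group of classes of Galois-invariant divisors of degree zero supported on the cusps. Gekeler [G3] proved that $\mathcal C(N)\subseteq\mathcal T(N)$. The *generalized Ogg conjecture* asserts equality; see [AHP, H1, H2].

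### Previous results

For a prime $\ell$, the equality $\mathcal T(N)_\ell=\mathcal C(N)_\ell$ was known in the following cases.

| Level $N$ | Primes $\ell$ | Source |
|---|---|---|
| prime | all | Pál [P] |
| $\mathfrak{pq}$ | $\ell\nmid q(q-1)\gcd(\lvert\mathfrak p\rvert+1,\lvert\mathfrak q\rvert+1)$ | Papikian–Wei [PW1] |
| certain levels of degree 3 | all | Papikian–Wei [PW1, PW2] |
| square-free, with a prime factor of degree $\ge\deg N-2$ | $\ell=p$ | Papikian–Wei [PW1] |
| square-free | $\ell\nmid q(q-1)$ | Papikian–Wei [PW3] |
| prime power | $\ell\nmid q(q-1)$ | Ho [H1] |

Over $\mathbb Q$, the corresponding conjecture was recently proved by Najman, Nie, Wei, Zhu and Zou [NNWZZ], who also report an announcement by Laurent. Both works use the unbounded denominators theorem of Calegari, Dimitrov and Tang [CDT], which is a theorem in characteristic zero.

### New results

**Theorem A.** *For every $q$ and every monic $N\in A$, we have $\mathcal T(N)=\mathcal C(N)$.*

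In particular, the computations of $\mathcal C(\mathfrak{pq})$ in [PW1] and of $\mathcal C(\mathfrak p^r)$ by Ho (see [H1]) give the full rational torsion at those levels.

Put $k=\overline{\mathbb F}_q$, $A_k=k[T]$ and $F_k=k(T)$. Let $\varphi\in\operatorname{Gal}(F_k/F)$ be the $q$-Frobenius. Let $\Gamma_1(N)\subseteq\Gamma_0(N)$ be the subgroup with upper left entry $\equiv1\bmod N$. The Shimura subgroup is $\mathcal S(N)=\ker(J_0(N)\to J_1(N))$.

**Theorem B.** *Every point of $p$-power order in $J_0(N)(F_k)$ lies in $\mathcal C(N)$. For every torsion point $P\in J_0(N)(F_k)$,*
$$(\varphi-1)P\in\mathcal S(N),\qquad(\varphi-q)P\in\mathcal C(N).$$
*Hence $(q-1)P\in\mathcal C(N)+\mathcal S(N)$, and every $\mu$-type subgroup of $J_0(N)$ of order prime to $q(q-1)$ lies in $\mathcal S(N)$.*

The last assertion is the analogue of Vatsal's theorem [V]. It was known for prime $N$ by [P]. It can fail at primes dividing $q-1$ [PW1, §8.2].

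### Method

For $\ell\ne p$, we compare a torsion point with Eisenstein series through Fourier coefficients, as in [P, PW1]. What remains is a character of $\Gamma_0(N)$, and we prove in §3 that it is a congruence character. That proof borrows the strategy of [CDT]: a dimension bound is played against amplification by level raising. Theorem 3.1 plays the role that [CDT] plays in [NNWZZ].

For $\ell=p$, a rational torsion point is not known in advance to be Eisenstein. We instead differentiate with respect to $T$. This gives an integrality condition on a measure, and in §5 we classify all measures satisfying it.

## 2. Preliminaries

Since $J_0(1)=0$, we assume $N$ nonconstant unless stated otherwise. Divisors of $N$ and primes $v$ of $A$ are monic. The bottom row of a matrix $\gamma$ is written $(c,d)$. Put
$$B_a=\begin{pmatrix}a&0\\0&1\end{pmatrix},\qquad\kappa=(q-1)(q^2-1).$$
Let $F_\infty=\mathbb F_q((1/T))$, with $|T|=q$, and let $\Omega=\mathbb C_\infty\setminus F_\infty$. Extend $\varphi$ to an isometric automorphism of $\mathbb C_\infty$ over $F_\infty$.

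### 2.1. Expansions

The facts in this subsection are standard; see [G1, G2, GR].

Let $e(z)=\tilde\pi z\prod_{0\ne a\in A}(1-z/a)$, where $\tilde\pi$ is the Carlitz period. This function is $\mathbb F_q$-linear with kernel $A$, and
$$e(Tz)=Te(z)+e(z)^q,\qquad \prod_{x\in a^{-1}A/A}e(z+x)=e(az)\in A[e(z)]\quad(a\text{ monic}).\tag{1}$$
Put $\lambda=e(1/T)$ and $K=F_\infty(\lambda)$, so that $\lambda^{q-1}=-T$. For $x\in F_\infty$ we have $e(x)\in\lambda F_\infty$, and $|e(x)|=|\lambda Tx|$ if $|x|<1$. Let $\partial$ be the derivation $d/dT$ of $F_\infty^{\rm sep}$. It is continuous on $K$.

Write $|z|_i=\operatorname{dist}(z,F_\infty)$. Every $\mathrm{GL}_2(A)$-orbit in $\Omega$ contains a point with $|z|_i\ge1$, and
$$|\gamma z|_i=|z|_i/|cz+d|^2\le\max(|z|_i,|z|_i^{-1}).\tag{2}$$
Put $t=1/e(z)$ and $\rho=q^{-q/(q-1)}$. Then $t$ identifies $A\backslash\{|z|_i\ge1\}$ with $\{0<|t|\le\rho\}$. On this set $|t|$ is a decreasing function of $|z|_i$, equal to $\rho^{q^s}$ when $|z|_i=q^s$ with $s\in\mathbb Z_{\ge0}$.

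The normalized discriminant $\Delta$ has weight $q^2-1$, is defined over $F_\infty$, and has no zero on $\Omega$. Put $\Delta_a(z)=\Delta(az)$. We have
$$\operatorname{dlog}\Delta=\sum_{a\text{ monic}}\operatorname{dlog}e(az).\tag{3}$$
The $j$-invariant satisfies $t^{q-1}j\in A[[t]]^\times$, and
$$F(X_0(N))=F(j(z),j(Nz))\subset\operatorname{Frac}A[[t]].$$
This field contains $\prod_{a\mid N}\Delta_a^{b_a}$ whenever $\sum b_a=0$. The map $\Omega\to Y_0(N)^{\rm an}$ is defined over $F_\infty$ and is étale where $j\neq0$. The cusps are defined over $F^{\rm sep}$, and the cusp $\infty$ is rational.

There are units $h$ and $G_v$ on $\Omega$ such that $h^{q-1}=-\Delta$, the power $G_v^\kappa$ is a constant times $\Delta^{|v|}/\Delta_v$, and
$$\begin{aligned}h(\gamma z)&=(\det\gamma)^{-1}(cz+d)^{q+1}h(z)&&(\gamma\in\mathrm{GL}_2(A)),\\G_v(\gamma z)&=\chi_v(d)^{-1}(cz+d)^{(|v|-1)/(q-1)}G_v(z)&&(\gamma\in\Gamma_0(v)).\end{aligned}\tag{4}$$
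Here $\chi_v:(A/v)^\times\to\mathbb F_q^\times$ is the norm. See [G2, §3] or [PW1, §6] for $G_v$.

### 2.2. Units and measures

A *measure* is a finitely additive function on compact open sets. By van der Put's theorem [vdP], there is a continuous $\mathrm{GL}_2(F_\infty)$-equivariant isomorphism $u\mapsto\mu_u$ from $\mathcal O(\Omega)^\times/\mathbb C_\infty^\times$ to the group of $\mathbb Z$-valued measures of total mass zero on $\mathbb P^1(F_\infty)$. It sends $z-x$ to the Dirac measure at $x$ minus that at $\infty$.

If $u$ is $A$-periodic, then $\mu_u$ induces a measure on the compact group $G=F_\infty/A$, and
$$u(z)=\text{const}\cdot\lim\prod_Ue(z-x_U)^{\mu_u(U)}.\tag{5}$$
The limit is over finer and finer partitions of $G$ into balls $U\ni x_U$. Indeed, the products converge uniformly on affinoids to a unit with the same measure as $u$.

On $A$-periodic measures on $F_\infty$, define
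$$(B_a\mu)(X)=\mu(aX),\qquad(U_v\mu)(X)=\sum_{b\bmod v}\mu\Big(\frac{X+b}v\Big),\qquad T_v=U_v+B_v.$$
The first two correspond to $u\mapsto u(az)$ and $u\mapsto\prod_bu((z+b)/v)$.

Let $\Psi(x)=\zeta_p^{\operatorname{Tr}y_0(x)}$, where $y_0(x)$ is the coefficient of $T^{-1}$ in $x$. Let $\mu$ be an $\mathbb F_q^\times$-invariant measure on $G$ with values in a $\mathbb Z[1/p]$-module. Its Fourier coefficients
$$\hat\mu(a)=\int_G\Psi(ax)\,d\mu(x)\qquad(a\in A)$$
lie in that module, depend only on the ideal $(a)$, and determine $\mu$. We have $\widehat{U_v\mu}(a)=\hat\mu(va)$ and $\widehat{B_b\mu}(a)=|b|\hat\mu(a/b)$, the latter being zero if $b\nmid a$. By [G2, §2], $T_v\mu_\Delta=(1+|v|)\mu_\Delta$ for all $v$, and
$$\hat\mu_\Delta(0)=-(q-1),\qquad\hat\mu_\Delta(a)=\kappa\sum_{b\mid a,\ b\text{ monic}}|b|\quad(a\neq0).\tag{6}$$

### 2.3. Theta functions

Call a divisor on $X_0(N)$ *good* if it has degree zero and is supported on points of $Y_0(N)(F^{\rm sep})$ with $j\ne0$. Let $E$ be $F$ or $F_k$. Since the curve has a rational point, Bertini's theorem shows that every point of $J_0(N)(E)$ is represented by a good $E$-rational divisor.

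Write a good divisor as $D=\sum_i([\omega_i]-[\eta_i])$ with $\omega_i,\eta_i\in\Omega$. By [GR, §5], the product
$$\theta_D(z)=\prod_i\prod_{\gamma\in\Gamma_0(N)/\mathbb F_q^\times}\frac{z-\gamma\omega_i}{z-\gamma\eta_i}$$
converges locally uniformly to a meromorphic function whose divisor is the pullback of $D$. It transforms under $\Gamma_0(N)$ by a character. In particular it is $A$-periodic, since nontrivial translations have order $p$.

*The $t$-expansion of $\theta_D$ has coefficients in $F_\infty^{\rm sep}$.* Indeed, by étaleness all $\omega_i,\eta_i$ lie in a finite separable extension $K'$ of $K$. Grouping the factors by translations expresses $\theta_D$ as a product of terms
$$\frac{1-e(\gamma\omega_i)t}{1-e(\gamma\eta_i)t}\in K'[[t]].$$
By (2), these terms are units on a fixed small disc about $t=0$. Their product converges uniformly on the boundary of the disc, hence coefficientwise, and $K'$ is complete.

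### 2.4. Groups

Let $\Sigma(N)$ be the group of matrices in $\mathrm{SL}_2(A)$ congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo $N$. For $v\nmid N$, let $\Sigma(N)[1/v]$ be the analogous subgroup of $\mathrm{SL}_2(A[1/v])$. We use two theorems, in which $N=1$ is allowed.

* **Ihara's amalgam** [S2, II.1.4]. The group $\Sigma(N)[1/v]$ is the amalgam of $\Sigma(N)$ and $B_v^{-1}\Sigma(N)B_v$ along $\Sigma(N)\cap\Gamma_0(v)$.
* **The congruence subgroup property** [S1]. Every finite-index subgroup of $\mathrm{SL}_2(A[1/v])$ contains a principal congruence subgroup.

For a character $\psi$, put $\psi^{(v)}(\gamma)=\psi(B_v\gamma B_v^{-1})$.

**Lemma 2.1.** *Let $v\nmid N$, and let $\psi_0,\psi_1$ be characters of $\Sigma(N)$ of finite order prime to $p$. If $\psi_0\psi_1^{(v)}=1$ on $\Sigma(N)\cap\Gamma_0(v)$, then $\psi_0=\psi_1=1$.*

*Proof.* The characters $\psi_0$ and $(\psi_1^{(v)})^{-1}$ glue to a character of $\Sigma(N)[1/v]$. It factors through the image of this group in $\mathrm{SL}_2(A/M)$ for some multiple $M$ of $N$ prime to $v$. That image is a product of $p$-groups and groups $\mathrm{SL}_2(A/w^i)$, so it is generated by elements of $p$-power order. ∎

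**Lemma 2.2.** *If $v\mid N$, then $\Gamma_0(N)$ and the translations by $v^{-1}A$ generate $B_v^{-1}\Gamma_0(N/v)B_v$.*

*Proof.* After conjugating, we must generate $\Gamma_0(N/v)$ by the translations by $A$ and the matrices in $\Gamma_0(N/v)$ whose upper right entry is divisible by $v$. Let $\gamma\in\Gamma_0(N/v)$. If $v\nmid d$, left multiplication by a translation makes the upper right entry divisible by $v$. If $v\mid d$, then $v$ divides neither $N/v$ nor the upper right entry. Left multiplication by $\left(\begin{smallmatrix}1&0\\N/v&1\end{smallmatrix}\right)$ then reduces to the first case. ∎

### 2.5. Integrality

**Lemma 2.3.** *Let $g\in F_k(X_0(N))^\times$. Suppose that $m\mid\operatorname{ord}_xg$ for every closed point $x$ of $Y_0(N)_{F_k}$ with $j(x)\ne0$. Then*
$$g=\alpha\,t^\nu g_0H^m$$
*with $\alpha\in F_k^\times$, $\nu\in\mathbb Z$, $g_0\in1+tA_k[[t]]$ and $H\in\operatorname{Frac}A_k[[t]]$.*

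*Proof.* The ring $A_k[[t]]$ is factorial. Consider a prime element other than $t$ and the primes of $A_k$, up to units. Its valuation vanishes on $F_k^\times$ and on $j$. So its restriction to $F_k(X_0(N))$ is either trivial or an integer multiple of some $\operatorname{ord}_x$ with $j(x)\neq0,\infty$. The exponent of this prime in $g$ is therefore divisible by $m$. ∎

## 3. Kummer characters are congruence characters

Fix a prime $\ell\ne p$. Call a character $\psi:\Gamma_0(N)\to\mathbb C_\infty^\times$ *Kummer of weight $w\in\mathbb Z$* if there is a nonzero meromorphic function $f$ on $\Omega$ with
$$f(\gamma z)=\psi(\gamma)(cz+d)^wf(z),\qquad f^m=g\prod_{a\mid N}\Delta_a^{b_a}.\tag{7}$$
Here $m$ is a power of $\ell$, $g\in F_k(X_0(N))^\times$, and $b_a\in\mathbb Z$. Necessarily $\psi^m=1$ and $mw=(q^2-1)\sum b_a$.

The Kummer characters of all weights form a group $\mathcal K(N)$. If $\psi\in\mathcal K(N)$, then $\psi$ and $\psi^{(v)}$ restrict to elements of $\mathcal K(Nv)$, as $f(z)$ and $f(vz)$ show.

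**Theorem 3.1.** *Every $\psi\in\mathcal K(N)$ is trivial on $\Sigma(N)$.*

We first bound $\#\mathcal K(N)$. Put $L=T^2N^2$, and let $Z$ be the affinoid $\{|z|\le1,\ |z|_i\ge|L|^{-1}\}$.

**Lemma 3.2.** *Let $\Phi=\alpha t^\nu+\cdots$, with $\alpha\neq0$, be holomorphic on $\Omega$, $A$-periodic, and invariant under $z\mapsto z/(1-Nz)$. If $|\Phi|\le S$ on $Z$, then*
$$|\alpha|\le S\rho^{(q^2-2)\nu/|L|}.$$

*Proof.* The circle $|t|=\rho$ is the image of $\{|z|=|z|_i=1\}\subset Z$. The maximum principle for $\Phi/t^\nu$ gives
$$|\Phi|\le S(|t|/\rho)^\nu\qquad(0<|t|\le\rho).\tag{8}$$
The function $\Phi_L(z)=\prod_{\deg b<\deg L}\Phi((z+b)/L)$ is holomorphic and $A$-periodic. By (1), its leading term is $\alpha^{|L|}t^\nu$. Hence
$$|\alpha|^{|L|}\rho^\nu\le\sup_{|z|=|z|_i=1}|\Phi_L(z)|.$$
For such $z$, every point $(z+b)/L$ lies in $Z$, so every factor of $\Phi_L(z)$ has absolute value at most $S$.

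For the factor with $b=L/N$ we use a different bound. The map $z\mapsto z/(1-Nz)$ sends $z/L+1/N$ to $-1/N-T^2/z$, whose distance to $F_\infty$ is $q^2$. By (8), this factor has absolute value at most $S\rho^{(q^2-1)\nu}$. Thus $|\alpha|^{|L|}\rho^\nu\le S^{|L|}\rho^{(q^2-1)\nu}$. ∎

**Proposition 3.3.** *We have $\#\mathcal K(N)\ll|N|^6$, with an implied constant depending only on $q$.*

*Proof.* The trivial character is Kummer of weight $q^2-1$. So the characters of weight zero form a subgroup of index at most $q^2-1$, and it suffices to count them.

Let $\psi$ have weight zero. Then we may write $f^m=g\in F_k(X_0(N))$. Since $m$ is prime to $p$, the function $g$ satisfies the hypothesis of Lemma 2.3, and $g_0$ is an $m$-th power in $1+tA_k[[t]]$. Also $f$ is $A$-periodic, and it is meromorphic at $t=0$ because $f^m$ is. Hence a constant multiple of $f$ lies in $\operatorname{Frac}A_k[[t]]$ and is algebraic over $F_k(j)$.

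Multiply this function by a nonzero element of $A_k[j]$ to make it integral over $A_k[j]$. The result $f_\psi$ has character $\psi$ and is holomorphic on $\Omega$. Its expansion lies in the normal ring $A_k((t))$.

Take $\delta$ distinct characters of weight zero. Their functions $f_\psi$ are linearly independent over $\mathbb C_\infty(j)$. So the $k$-span $V_M$ of the functions
$$T^aj^bf_\psi\qquad(0\le a,b<M)$$
has dimension $\delta M^2$. Every $\Phi\in V_M$ has the invariance required in Lemma 3.2, because the characters kill elements of order $p$.

By (2), each point of $Z$ is $\mathrm{GL}_2(A)$-equivalent to a point with $\rho^{|L|}\le|t|\le\rho$. Therefore $\log_q|j|\le O(|L|)$ on $Z$. For all sufficiently large $M$, every nonzero $\Phi=\alpha t^\nu+\cdots\in V_M$ thus satisfies
$$\nu\ge-qM,\qquad\log_q\sup_Z|\Phi|\le c_1|L|M.$$
Since $0\ne\alpha\in k[T]$, Lemma 3.2 gives
$$0\le\deg\alpha\le c_1|L|M-c_2\nu/|L|.$$
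Here $c_1,c_2>0$ depend only on $q$.

So $\nu$ takes $O(|L|^2M)$ values. For each value, the possible leading coefficients lie in a $k$-space of dimension $O(|L|M)$. Filtering $V_M$ by order in $t$ gives $\delta M^2\ll|L|^3M^2$, and $|L|=q^2|N|^2$. ∎

*Proof of Theorem 3.1.* Restrict the characters in $\mathcal K(N)$ to $\Sigma(N)$, and let $V(N)$ be the $\ell$-torsion of the resulting finite $\ell$-group. Put $\delta(N)=\dim_{\mathbb F_\ell}V(N)$. Suppose that $\delta(N)\ge1$.

For $v\nmid N$, consider the homomorphism
$$V(N)^2\to V(Nv),\qquad(\psi_0,\psi_1)\mapsto\psi_0\psi_1^{(v)}.\tag{9}$$
If a pair is in the kernel, then on $\Sigma(N)\cap\Gamma_0(v)$ we have $\psi_0\psi_1^{(v)}(\gamma)=\varepsilon(d)$, where $\varepsilon$ is a character of $(A/v)^\times$ with $\varepsilon^\ell=1$. By Lemma 2.1, $\varepsilon$ determines the pair. Since $(A/v)^\times$ is cyclic, we obtain, at every level,
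$$\delta(Nv)\ge2\delta(N)-1.\tag{10}$$

We next find one $v$ for which (9) is injective. The integers $1+q+\dots+q^{i-1}$ cannot be divisible by $\ell$ for two consecutive values of $i$. Also, each invertible residue class modulo $N$ contains primes of every sufficiently large degree [Ro, Theorem 4.8]. So we may choose $v$ in any prescribed invertible class with
$$\ell\nmid(|v|-1)/(q-1).$$
It then suffices to show that $\varepsilon$ is trivial on $\mathbb F_q^\times$. This is automatic if $q=2$.

If $q>2$, let $\zeta$ generate $\mathbb F_q^\times$ and take $v\equiv1-\zeta\pmod N$. Put $d=v+\zeta$, so that $d\equiv1\pmod N$. Choose $\gamma\in\Sigma(N)\cap\Gamma_0(v)$ with bottom row $(Nv,d)$. Right multiplication by elementary matrices in $\Sigma(N)$ transforms the bottom rows of $\gamma$ and $B_v\gamma B_v^{-1}$ as follows:
$$(Nv,d)\to(-N\zeta,d)\to(-N\zeta,1)\to(0,1),\qquad(N,d)\to(N,1)\to(0,1).$$
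Both matrices are therefore products of elements of order $p$ in $\Sigma(N)$. So $\varepsilon(\zeta)=\varepsilon(d)=1$, as required.

Thus $N_0=Nv$ has $\delta(N_0)\ge2$. Put $N_i=N_{i-1}v_i$, where $v_i$ is a prime of degree $\deg N_0+i$. By (10), $\delta(N_i)\ge2^i+1$, while $\deg N_i=O(i^2)$. Proposition 3.3 gives $\ell^{2^i}\ll q^{O(i^2)}$, which is false for large $i$. ∎

## 4. Torsion prime to $p$

Keep $\ell\ne p$, and write $X=X_0(N)$ and $J=J_0(N)$. Let $T_v$ (for $v\nmid N$) and $U_v$ (for $v\mid N$) act on $J$ through the $F$-rational correspondences that act on functions as in §2.2.

**Lemma 4.1.** *Let $\mathrm{Fr}$ be an arithmetic Frobenius element at $v$, and put $S=\mathrm{Fr}+|v|\mathrm{Fr}^{-1}$. On $J[\ell^\infty]$ we have $T_v=S$ if $v\nmid N$, and*
$$U_v^{r-1}(U_v^2-SU_v+|v|)=0\qquad\text{if }v^r\,\|\,N,\ r\ge1.$$

*Proof.* It suffices to check these identities on the rational Tate module. The first is the Eichler–Shimura relation.

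For the second, let $\alpha,\beta:X_0(N)\to X_0(N/v)$ be induced by $z\mapsto z$ and $z\mapsto vz$. If $r\ge2$, then $U_v=\alpha^*\beta_*$ and $U_v\alpha^*=\alpha^*U_v$. This reduces the claim to $r=1$.

For $r=1$, split the rational Tate module into its $v$-old and $v$-new parts. On the old part, the claim follows from
$$U_v\alpha^*=\alpha^*T_v-\beta^*,\qquad U_v\beta^*=|v|\alpha^*,$$
together with $T_v=S$ at level $N/v$.

On the new part, $U_v=-W_v$, where $W_v$ is the Atkin–Lehner involution. The fibre of $X$ at $v$ consists of two copies of $X_0(N/v)$ crossing at the supersingular points [PW1, §5]. The involution $W_v$ exchanges the copies and acts on the crossing points as Frobenius. Thus the new part has toric reduction, with Frobenius acting on the character group as $-W_v$ (compare [Ri, §3]). So $(\mathrm{Fr}-U_v)(\mathrm{Fr}-|v|U_v)=0$ there. Since $U_v^2=1$, this says $S=(1+|v|)U_v$, which gives the claim. ∎

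Let $P\in J[\ell^\infty]$ be represented by $D$, with $mD=\operatorname{div}g$ for a power $m$ of $\ell$. By §2.3 we can write $g=uH^m$, with $u\in\mathcal O(\Omega)^\times$ and $H$ meromorphic on $\Omega$. Put
$$\mu_P=\mu_u/m\pmod{\mathbb Z_{(\ell)}}.$$
This $\mathbb Q/\mathbb Z_{(\ell)}$-valued measure is independent of the choices and is $\Gamma_0(N)$-invariant. The map $P\mapsto\mu_P$ is additive and commutes with $T_v$ and $U_v$. Moreover $\mu_{\varphi P}=\mu_P$, since $\varphi$ is an isometry fixing $F_\infty$.

**Proposition 4.2.** *Let $P\in J(F)$ have $\ell$-power order, and represent it by a good $F$-rational divisor $D$. There are an integer $s$ prime to $\ell$ and a function $f$ satisfying (7), with $g\in F(X)$, whose divisor is the pullback of $sD$.*

*Proof.* By Lemma 4.1, the measure $\mu_P$ is killed by
$$T_v-1-|v|\quad(v\nmid N),\qquad U_v^{r-1}(U_v-1)(U_v-|v|)\quad(v^r\,\|\,N).\tag{11}$$
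So is $\mu_{\Delta_a}=B_a\mu_\Delta$ for each $a\mid N$. This follows from $T_v\mu_\Delta=(1+|v|)\mu_\Delta$, from $U_vB_v=|v|$, and from the fact that operators at distinct primes commute.

The relations (11) are recurrences for Fourier coefficients. They determine all coefficients at nonzero indices from those at the divisors of $N$. By (6), the matrix $(\hat\mu_{\Delta_a}(b)/\kappa)_{a,b\mid N}$ is integral and triangular, with powers of $p$ on the diagonal.

Write $mD=\operatorname{div}g$ with $g\in F(X)$, and put $u=g/\theta_D^m$. By the previous paragraph, there are $x_a\in\mathbb Q$ such that the measure
$$\nu=\frac{\mu_u}m-\sum_{a\mid N}x_a\frac{\mu_{\Delta_a}}\kappa$$
has $\hat\nu(b)\in\mathbb Z_{(\ell)}$ for all $b\ne0$. On $F_\infty$ we then have
$$\nu\equiv\epsilon\cdot\mathrm{vol}\pmod{\mathbb Z_{(\ell)}}$$
for some $\epsilon\in\mathbb Q/\mathbb Z_{(\ell)}$, where $\mathrm{vol}$ is Haar measure with $\mathrm{vol}(G)=1$.

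Let $\gamma=\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$, and let $U$ be a small ball on which $|Nx+1|=q$. Under $\gamma$, the functions $u$ and $\Delta_a$ change by constants and powers of $Nz+1$. The measure of $Nz+1$ is supported on $\{-1/N,\infty\}$, so $\nu(\gamma U)=\nu(U)$. But $\mathrm{vol}(\gamma U)=q^{-2}\mathrm{vol}(U)$. Hence $(q^2-1)\epsilon=0$.

By (6), $\mu_\Delta/\kappa\equiv-(q^2-1)^{-1}\mathrm{vol}$. So after adding an integer to $x_1$, we may assume $\epsilon=0$. Then $\nu$ is $\mathbb Z_{(\ell)}$-valued on $\mathbb P^1(F_\infty)$, with bounded denominators.

Choose $s$ prime to $\ell$ such that $s\nu$ is $\mathbb Z$-valued and all $sx_a/\kappa$ lie in $\mathbb Z[1/\ell]$. Choose a power $m'\ge m$ of $\ell$ such that all $b_a=-m'sx_a/\kappa$ are integers. By van der Put's theorem, there is a unit $u_1$ with
$$u_1^{m'}=u^{sm'/m}\prod\Delta_a^{b_a}.$$
Put $f=u_1\theta_D^s$. Then $f^{m'}=g^{sm'/m}\prod\Delta_a^{b_a}$, and $f$ has the required divisor.

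Finally, for $\gamma\in\Gamma_0(N)$, the unit $f(\gamma z)/f(z)$ has $m'$-th power $(cz+d)^{(q^2-1)\sum b_a}$. Taking measures for one $\gamma$ with $c\neq0$ shows that $m'$ divides the exponent. This gives the transformation law in (7). ∎

**Proposition 4.3.** *We have $\mathcal T(N)_\ell\subseteq\mathcal C(N)$.*

*Proof.* Take $P,D,s,f$ as in Proposition 4.2, and let $\psi$ be the character of $f$. By Theorem 3.1, $\psi$ factors through
$$\Gamma_0(N)/\Sigma(N)\cong(A/N)^\times\times\mathbb F_q^\times,\qquad\gamma\mapsto(d,\det\gamma).$$
A power of $f$ is defined over $F_\infty$. So $f^\varphi=\varphi\circ f\circ\varphi^{-1}$ is a constant multiple of $f$. Its character is $\psi^q$, and hence $\psi^{q-1}=1$. Thus $\psi$ is a product of powers of $\det$ and of the characters $\chi_v(d)$ with $v\mid N$.

By (4), multiplying $f$ by powers of $h$ and the $G_v$ gives a function $f_1$ with the same divisor and with
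$$f_1(\gamma z)=(cz+d)^{w_1}f_1(z)\qquad(\gamma\in\Gamma_0(N)).$$
Scalar matrices show that $q-1\mid w_1$. We claim that we can arrange $q^2-1\mid w_1$.

* Suppose some $v\mid N$ has odd degree. The unit $G_v^{q-1}$ has trivial character and weight $|v|-1\equiv q-1\pmod{q^2-1}$. We multiply $f_1$ by a suitable power of it.
* Suppose every $v\mid N$ has even degree. Let $x^2-\alpha x+\beta$ be the minimal polynomial of a generator of $\mathbb F_{q^2}^\times$. By Hensel's lemma it has a root $a$ modulo $N$, so
$$\begin{pmatrix}a&1\\a(\alpha-a)-\beta&\alpha-a\end{pmatrix}\in\Gamma_0(N).$$
This matrix fixes a point $z_0\in\Omega$ at which $cz_0+d$ has order $q^2-1$. There $j(z_0)=0$, so $f_1(z_0)\ne0,\infty$ because $D$ is good. Hence $q^2-1\mid w_1$.

Dividing by a power of $\Delta$ now gives a $\Gamma_0(N)$-invariant function $f_2$. By construction, some power of $f_2$ is a constant times an element of $F(X)$. So $f_2$ is a rational function on $X_{\mathbb C_\infty}$ with Galois-invariant divisor. That divisor agrees with $sD$ away from the cusps. Thus $sP\in\mathcal C(N)$, and so $P\in\mathcal C(N)$. ∎

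## 5. Integral measures

This section does not involve modular curves. Call an $\mathbb F_q$-valued measure $\mu$ on $G=F_\infty/A$ *integral* if
$$\int_Ge(x)^i\,d\mu\in A\quad\text{and}\quad\int_Ge(x)^i\,\partial(e(x))\,d\mu\in A\qquad\text{for all }i\ge0.$$
For monic $a$, let $\delta_a$ be the counting measure of the subgroup $a^{-1}A/A$. By (1), $\prod_{x\in a^{-1}A/A}(1-e(x)t)$ lies in $1+tA[t]$. Its logarithmic derivatives with respect to $t$ and $T$ show that $\delta_a$ is integral.

**Theorem 5.1.** *Every integral measure has the form $\sum_{a\text{ monic}}c_a\delta_a$ with $c_a\in\mathbb F_q$. On each locally constant function, the sum has only finitely many nonzero terms.*

### 5.1. Symbols

Write $x\in G$ as $\sum_{i\ge0}y_i(x)T^{-i-1}$. The locally constant functions $G\to\mathbb F_q$ form the ring $\mathbb F_q[y_0,y_1,\dots]/(y_i^q-y_i)$. Say that $\mu$ has *order $\ge d$* if it kills all polynomials in the $y_i$ of degree less than $d$.

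Let $R=\mathbb F_q[s_1,\dots,s_d]$, and let $\Lambda\subseteq R$ be the ring of symmetric polynomials. The *symbol* of a measure of order $\ge d$ is the linear form
$$\sigma:R\to\mathbb F_q,\qquad\sigma(s_1^{i_1}\cdots s_d^{i_d})=\int y_{i_1}\cdots y_{i_d}\,d\mu.$$
It vanishes exactly when $\mu$ has order $\ge d+1$. Since $y_i^q=y_i$, the symbol kills the kernel $I$ of the linear map
$$R\to\mathbb F_q[y_0,y_1,\dots]/(y_i^q),\qquad s_1^{i_1}\cdots s_d^{i_d}\mapsto y_{i_1}\cdots y_{i_d}.$$

**Lemma 5.2.** *We have $\Lambda I\subseteq I$.*

*Proof.* The space $I$ is spanned by two kinds of elements. The first are the differences $r-\pi r$, with $\pi$ a permutation of the variables. These are clearly preserved by $\Lambda$. The second, when $d\ge q$, are the products $(s_1\cdots s_q)^ir(s_{q+1},\dots,s_d)$.

For the second kind, expand an element of $\Lambda$ in monomial symmetric functions of $s_1,\dots,s_q$, with coefficients in the other variables. The orbit sum of $s_1^{j_1}\cdots s_q^{j_q}$ contributes to the image the factor $y_{i+j_1}\cdots y_{i+j_q}$ times the size of the orbit. That size is a multinomial coefficient with top entry $q$, so it is divisible by $p$ unless $j_1=\dots=j_q$. In the remaining case the factor is $y_{i+j_1}^q=0$. ∎

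Now suppose $d=n(q-1)$. Let $B$ be a commutative $\mathbb F_q$-algebra, and let $M$ be a free $B$-module with basis $m_1,\dots,m_n$. Let $\operatorname{Top}(M)$ be the degree $d$ part of
$$\operatorname{Sym}_B(M)/(m^q:m\in M)=B[m_1,\dots,m_n]/(m_1^q,\dots,m_n^q).$$
It is free of rank one, with basis $(m_1\cdots m_n)^{q-1}$. An endomorphism of $M$ acts on it by the $(q-1)$-st power of its determinant. Indeed, this is a polynomial identity in the matrix entries, and over a field it holds for diagonal and elementary matrices.

For monic $Q\in B[s]$ of degree $n$, take $M=B[s]/(Q)$ with basis $1,s,\dots,s^{n-1}$. Define an $\mathbb F_q$-linear map $\tau_Q:R\to B$ by sending $f_1(s_1)\cdots f_d(s_d)$ to the coordinate in $\operatorname{Top}(M)$ of the symmetric product of $f_1,\dots,f_d$. This construction commutes with base change in $B$. Multiplication by $T-s$ on $M[T]$ has determinant $Q(T)$, so
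$$\tau_Q(r\Pi)=Q(T)^{q-1}\tau_Q(r),\qquad\text{where }\ \Pi=\prod_{\nu=1}^d(T-s_\nu).\tag{12}$$
Here and below, linear maps on $R$ are applied coefficientwise to polynomials in $T$ and to Laurent series in $T^{-1}$.

**Lemma 5.3.** *If $a$ is monic of degree $n$, then $\delta_a$ has order $\ge n(q-1)$ and symbol $(-1)^n\tau_{a(s)}$.*

*Proof.* We have $y_i(x)=y_0(T^ix)$, and $(b,x)\mapsto y_0(bx)$ is a perfect pairing between $A/a$ and $a^{-1}A/A$. So $s^i\mapsto y_i$ identifies $\mathbb F_q[s]/(a(s))$ with the dual of $a^{-1}A/A$.

The sum over $\mathbb F_q^n$ of a monomial of degree at most $n(q-1)$ is zero unless every exponent equals $q-1$. In that case the sum is $(-1)^n$. ∎

### 5.2. Proof of Theorem 5.1

It suffices to prove the following claim.

> If an integral measure of order $\ge d$ has nonzero symbol $\sigma$, then $d=n(q-1)$ for some $n$, and $\sigma$ is a linear combination of the $\tau_{a(s)}$ with $a$ monic of degree $n$.

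Indeed, Lemma 5.3 then lets us subtract a combination of the $\delta_a$ to obtain an integral measure of order $\ge d+1$, and we iterate. The case $d=0$ of the claim is trivial, so let $d\ge1$.

**Step 1: a generating function.** Consider the Anderson–Thakur series [AT]
$$\omega(s)=\sum_{i\ge0}e(T^{-i-1})s^i=\lambda\,w(s,T).$$
By §2.1, $w\in1+T^{-1}\mathbb F_q[s][[T^{-1}]]$. By (1),
$$(s-T)\omega=\sum_{i\ge0} e(T^{-i-1})^qs^i.$$
The right side equals $\lambda^qw(s,T^q)$ and is killed by $\partial$. Therefore
$$T\,w(s,T^q)=(T-s)\,w(s,T),\qquad\partial\omega=\frac{\omega}{s-T}.\tag{13}$$

Put $W(T)=\prod_\nu w(s_\nu,T)\in1+T^{-1}\Lambda[[T^{-1}]]$. We have $e(T^ix)=\sum_jy_{i+j}(x)e(T^{-j-1})$. So for $r=s_1^{i_1}\cdots s_d^{i_d}$,
$$\int\prod_\nu e(T^{i_\nu}x)\,d\mu=\lambda^d\sigma(rW),$$
$$\int\partial\big(e(T^{i_1}x)\big)\prod_{\nu\ge2}e(T^{i_\nu}x)\,d\mu=\lambda^d\sigma\Big(\frac{rW}{s_1-T}\Big).$$
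By (1), both integrands lie in $A[e(x)]+A[e(x)]\,\partial(e(x))$. Hence both integrals lie in $A$.

For some $r$, the element $\sigma(rW)\in F_\infty$ is nonzero. Then $\lambda^d\in F_\infty$, so $d=n(q-1)$ and $\lambda^d=(-T)^n$. We conclude that
$$\sigma(rT^nW)\in A,\qquad\sigma\Big(\frac{rT^nW}{T-s_1}\Big)\in A\qquad\text{for all }r\in R.\tag{14}$$

**Step 2: a monic polynomial.** Let $\mathfrak a=\{b\in R:\sigma(bR)=0\}$. This ideal is stable under permutations of the variables. Let $Q\in\Lambda[T]$ be the polynomial part of $T^nW$. It is monic of degree $n$.

The first condition in (14) says that $T^nW\equiv Q(T)\pmod{\mathfrak a}$. The coefficient of $T^{-1}$ in $Q(T)/(T-s_1)$ is $Q(s_1)$. So the second condition and symmetry give
$$Q(s_\nu)\in\mathfrak a\qquad(1\le\nu\le d).\tag{15}$$
By (13), $T^dW(T^q)=\Pi\,W(T)$. Multiplying by $T^n$ gives
$$Q(T^q)\equiv\Pi\,Q(T)\pmod{\mathfrak a}.\tag{16}$$

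**Step 3: the symbol factors through $\tau_Q$.** Let $B$ be the image of $\Lambda$ in $R/\mathfrak a$, and regard $Q$ as a polynomial over $B$. Consider the map
$$B[s]^d\to\operatorname{Hom}_{\mathbb F_q}(B,\mathbb F_q),\qquad(f_1,\dots,f_d)\mapsto\big(b\mapsto\sigma(bf_1(s_1)\cdots f_d(s_d))\big).$$
It is $B$-multilinear and symmetric. By (15), it factors through $(B[s]/(Q))^d$. By Lemma 5.2, it vanishes when $q$ of its arguments equal the same power of $s$. Hence it factors through $\operatorname{Top}(B[s]/(Q))$.

Let $r_0\in R$ be a monomial in which each exponent $0,\dots,n-1$ occurs $q-1$ times. The factorization means that
$$\sigma(br)=\sigma\big(b\,\tau_Q(r)\,r_0\big)\qquad(b\in B,\ r\in R).\tag{17}$$

**Step 4: the algebra $B$ is split.** By (12) and (17), $\sigma(r\Pi)=\sigma(rQ(T)^{q-1})$ for every $r\in R$. Thus $\Pi=Q(T)^{q-1}$ in $B[T]$. The coefficients of $\Pi$ generate $\Lambda$, so the coefficients of $Q$ generate $B$.

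Equation (16) now reads $Q(T^q)=Q(T)^q$. So each coefficient $b$ of $Q$ satisfies $b^q=b$, and $B$ is a finite product of copies of $\mathbb F_q$.

The linear form $b\mapsto\sigma(br_0)$ is therefore a linear combination of algebra homomorphisms $\beta:B\to\mathbb F_q$. By (17), $\sigma$ is the same combination of the forms $\beta\circ\tau_Q=\tau_{\beta(Q)}$. Each $\beta(Q)\in\mathbb F_q[s]$ is monic of degree $n$. This proves the claim. ∎

## 6. The $p$-primary torsion

For monic $a$, put
$$\xi_a=\operatorname{dlog}e(az)=\tilde\pi a\,t(az)\,dz.$$
Any series $\sum c_a\xi_a$ with $c_a\in\mathbb F_p$ converges locally uniformly on $\Omega$. Such series are $A$-expansions in the sense of Petrov [Pe]. The coefficient of $dz$ in $\xi_a$ has order $|a|$ in $t$.

On $A$-periodic differentials, let $B_v$ be pullback by $z\mapsto vz$. Let $U_v$ be the sum of the pullbacks by $z\mapsto(z+b)/v$, and let $T_v=U_v+B_v$. Since $|v|=0$ in $\mathbb F_p$, equation (1) gives
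$$B_v\xi_a=\xi_{va},\qquad U_v\xi_a=\begin{cases}\xi_a&v\nmid a,\\0&v\mid a.\end{cases}\tag{18}$$

**Proposition 6.1.** *Let $N$ be monic, possibly $1$. Every $\Gamma_0(N)$-invariant differential $\xi=\sum c_a\xi_a$ with $c_a\in\mathbb F_p$ is an $\mathbb F_p$-linear combination of the $\operatorname{dlog}\Delta_a$ with $a\mid N$.*

*Proof.* We use induction on $\deg N$. Let $v\mid N$. Then $U_v\xi$ is $\Gamma_0(N)$-invariant, and
$$\xi-U_v\xi=B_v\xi',\qquad\xi'=\sum_a c_{va}\xi_a.$$
This difference is also invariant under translation by $v^{-1}A$. By Lemma 2.2, $\xi'$ is $\Gamma_0(N/v)$-invariant, so the induction hypothesis applies to it. We may therefore replace $\xi$ by $U_v\xi$. Doing this for each $v\mid N$, we may assume $c_a=0$ unless $(a,N)=1$.

Now let $v\nmid N$. By (18), $\xi-T_v\xi$ is a series in the $\xi_a$ with $v\mid a$. So it is invariant under translation by $v^{-1}A$, as well as under $\Gamma_0(N)$. By Lemma 2.2 at level $Nv$, it is invariant under $B_v^{-1}\Gamma_0(N)B_v$. By Ihara's amalgam, it is invariant under $\Sigma(N)[1/v]$, and in particular under translation by $A[1/v]$.

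Since $A[1/v]$ is dense in $F_\infty$, the differential $\xi-T_v\xi$ is a constant multiple of $dz$. Its expansion in $t$ has no constant term. Thus $T_v\xi=\xi$.

By (3), the differential
$$\xi^0=\sum_{(a,N)=1}\xi_a=\prod_{v\mid N}(1-B_v)\operatorname{dlog}\Delta$$
lies in the required span. By (18), it too is fixed by $T_v$ for $v\nmid N$. Put $\eta=\xi-c_1\xi^0$. For every finite set $S$ of primes not dividing $N$, we obtain
$$\prod_{v\in S}U_v\,\eta=\prod_{v\in S}(1-B_v)\,\eta.$$
If $\eta\neq0$, the right side has the same order in $t$ as $\eta$, because $B_v$ multiplies a positive order by $|v|$. The left side involves only those $\xi_a$ with $a\ne1$ prime to $N$ and to $S$. Its order therefore tends to infinity as $S$ grows. Hence $\eta=0$. ∎

**Proposition 6.2.** *If $P\in J(F_k)$ and $pP\in\mathcal C(N)$, then $P\in\mathcal C(N)$.*

*Proof.* Represent $P$ by a good $F_k$-rational divisor $D$. Then
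$$pD=D_\infty+\operatorname{div}g,$$
with $D_\infty$ an $F$-rational cuspidal divisor and $g\in F_k(X)^\times$. The function $u=g/\theta_D^p$ is an $A$-periodic unit on $\Omega$. Let $\mu$ be the reduction modulo $p$ of its measure on $G$.

We first show that $\mu$ is integral. Since $e(z-x)=t^{-1}(1-e(x)t)$, formula (5) and Lemma 2.3 give two expressions for $g$:
$$\alpha\,t^\nu g_0H^p=g=\alpha't^{\nu'}u_0\,\theta_D^p.\tag{19}$$
Here $g_0\in1+tA_k[[t]]$ and
$$u_0=\lim\prod_U(1-e(x_U)t)^{\mu_u(U)}\in1+tK[[t]].$$
By §2.3, all the series in (19) have coefficients in $F_\infty^{\rm sep}$, and hence $\alpha'\in F_\infty^{\rm sep}$.

We may therefore take logarithmic derivatives of (19) with respect to both $t\,d/dt$ and the coefficientwise derivation $\partial$. The $p$-th powers disappear. Comparing the terms of positive degree in $t$ gives
$$\frac{t}{g_0}\frac{dg_0}{dt}=-\sum_{i\ge1}t^i\int e(x)^i\,d\mu,\qquad\frac{\partial g_0}{g_0}=-\sum_{i\ge0}t^{i+1}\int e(x)^i\,\partial(e(x))\,d\mu.$$
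So all these integrals lie in $A_k\cap K=A$. Also $\mu(G)\in\mathbb F_p\subset A$. Thus $\mu$ is integral.

By Theorem 5.1, $\mu=\sum c_a\delta_a$. Applying an $\mathbb F_p$-linear projection $\mathbb F_q\to\mathbb F_p$, we may take $c_a\in\mathbb F_p$. This identity of measures can be integrated against any continuous function, by uniform approximation. From (5) and (1) we get
$$\operatorname{dlog}g=\operatorname{dlog}u=\int_G\operatorname{dlog}e(z-x)\,d\mu(x)=\sum c_a\xi_a.$$
By Proposition 6.1, $\operatorname{dlog}g=\sum_{a\mid N}b_a\operatorname{dlog}\Delta_a$ with $b_a\in\mathbb F_p$.

Under $\gamma\in\Gamma_0(N)$, each $\operatorname{dlog}\Delta_a$ changes by $-\operatorname{dlog}(cz+d)$. Since $\operatorname{dlog}g$ is invariant, $\sum b_a=0$ in $\mathbb F_p$. Lift the $b_a$ to integers with sum zero, and put $g_1=\prod\Delta_a^{b_a}\in F(X)$.

Then $d(g/g_1)=0$, so $g/g_1=f^p$ for some $f\in\mathbb C_\infty(X)$. Consequently
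$$p(D-\operatorname{div}f)=D_\infty+\operatorname{div}g_1.$$
The right side is cuspidal and Galois-invariant, so $D-\operatorname{div}f$ is too. Hence $P\in\mathcal C(N)$. ∎

## 7. Proofs of the main theorems

By Proposition 6.2 and induction on the order, every point of $p$-power order in $J(F_k)$ lies in $\mathcal C(N)$. Together with Proposition 4.3 and the inclusion $\mathcal C(N)\subseteq\mathcal T(N)$, this proves **Theorem A**. It also proves Theorem B for points of $p$-power order.

Now let $P\in J(F_k)$ have $\ell$-power order, with $\ell\ne p$, and put $P'=(\varphi-1)P$. Then $\mu_{P'}=0$. Represent $P'$ by a good $F_k$-rational divisor $D$, with $mD=\operatorname{div}g$ and $g\in F_k(X)$. By van der Put's theorem, $g=f^m$ for a meromorphic function $f$ on $\Omega$.

The character $\psi$ of $f$ is Kummer of weight zero, so it is trivial on $\Sigma(N)$ by Theorem 3.1. It is also trivial on diagonal matrices, because $f$ is finite and nonzero at $t=0$. Hence it is trivial on $\Gamma_1(N)$. Thus $f$ is a rational function on $X_1(N)$ whose divisor is the pullback of $D$, and $P'\in\mathcal S(N)$.

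The function $f^\varphi$ has character $\psi^q$. So $f^\varphi/f^q$ is a rational function on $X$, with divisor $\varphi D-qD$. It follows that $(\varphi-1)(\varphi-q)P=0$. Therefore $(\varphi-q)P$ is $F$-rational, and it lies in $\mathcal C(N)$ by Theorem A.

Subtracting gives $(q-1)P\in\mathcal C(N)+\mathcal S(N)$. Finally, the points of a $\mu$-type subgroup of order prime to $p$ are defined over $F_k$ and satisfy $\varphi P=qP$. For these points, $(q-1)P=(\varphi-1)P\in\mathcal S(N)$. This proves **Theorem B**. ∎
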